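\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\sJ}{\mathsf J}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Op}{Op}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=4pt}
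\title{Weyl's Law and Smooth Rigidity\\ for Analytically Integrable Geodesic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove a power saving in Weyl's law for every closed real-analytic
manifold with analytically Liouville integrable geodesic flow, unless all
normal Jacobi fields are bounded on an open set of geodesics. The integrals
may have arbitrary singularities, and no commuting operators are assumed.
On a surface the only exceptions are the metrics with all geodesics closed.
We also show that an exotic torus carries no analytically integrable
geodesic flow.
\end{abstract}

\section{Introduction}\label{sec:intro}
Throughout, $(M^n,g)$ is a closed connected real-analytic Riemannian
manifold with $n\geq2$. Put $E=\frac12|p|_g^2$ and $S=\{E=1/2\}\subset T^*M$,
and let $\pi:S\to M$ be the projection. We write $\varphi_t$ for the
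geodesic flow on $S$, $V$ for its generator, $\alpha=p\,dq$ for the contact
form, $\mu$ for the Liouville measure, and $d$ for the Sasaki distance.

\begin{definition}\label{def:int}
The metric $g$ is \emph{analytically integrable} if some neighborhood of
$S$ carries Poisson commuting real-analytic functions $F_1=E,F_2,\dots,F_n$
whose differentials are independent at a dense set of points of $S$.
\end{definition}

Let $0=\lambda_0<\lambda_1\leq\cdots$ be the eigenvalues of
$Q=\sqrt{-\Delta_g}$, and set
\[
 \cN(\lambda)=\#\{j:\lambda_j\leq\lambda\},\qquad
 c_M=(2\pi)^{-n}\vol(B^n)\vol_g(M).
\]

\begin{theorem}[Power saving in Weyl's law]\label{thm:weyl}
Let $g$ be analytically integrable. Assume that
\begin{equation}\tag{J}\label{eq:J}
 \parbox{0.8\textwidth}{the geodesics that carry an unbounded normal Jacobi
 field are dense in $S$.}
\end{equation}
Then there is $\varepsilon>0$ such that
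\begin{equation}\label{eq:weyl}
 \cN(\lambda)=c_M\lambda^n+O(\lambda^{n-1-\varepsilon}).
\end{equation}
\end{theorem}

Some assumption such as \eqref{eq:J} is needed, since \eqref{eq:weyl} fails
on the round sphere. Condition \eqref{eq:J} says only that the frequency
vector of the Liouville tori is not constant on any open family
(Lemma~\ref{lem:twist}). It holds for every Riemannian product, because
varying the ratio of the speeds in the two factors gives a linearly growing
normal Jacobi field.

For a general metric the remainder is $O(\lambda^{n-1})$ \cite{H68}. It is
$o(\lambda^{n-1})$ if closed geodesics have measure zero \cite{DG}, and a
logarithm is gained under many dynamical hypotheses \cite{Be,Vo1,CG}.
Power savings are known in much more special situations. These include flat
tori, generic systems with commuting operators and global action variables
\cite{CdV}, nondegenerate Liouville metrics on $\T^2$ \cite{KMS}, products
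of spheres \cite{IW}, and the examples of \cite{Vo2}. Volovoy \cite{Vo1}
and Ivrii \cite{Iv} showed that a power saving follows from polynomial
bounds on the flow and on the measure of almost periodic orbits. Our
contribution is to prove such bounds from analytic integrability alone.

The starting point is the work of Chen and Jiang \cite{CJ}, who proved the
conjecture of Bolsinov and Taimanov \cite{BT} that these flows have zero
topological entropy; see also \cite{LLZ}. They showed that the periods of
the Liouville tori are built from subanalytic functions and logarithms, and
deduced upper bounds on numbers of geodesics. We use the same description
to obtain \emph{lower} bounds on the variation of the frequencies, valid
polynomially close to the singular fibers. The outcome is the following.

\begin{theorem}[Polynomial non-recurrence]\label{thm:rec}
Let $g$ be analytically integrable and satisfy \eqref{eq:J}, and let
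$t_0>0$. There are $a,N_0,C>0$ such that, for all $T\geq1$,
\[
 \mu\bigl\{z\in S:\ d(\varphi_tz,z)<T^{-N_0}\text{ for some }
 t_0\leq|t|\leq T\bigr\}\leq CT^{-a}.
\]
\end{theorem}

On surfaces we can decide exactly when \eqref{eq:weyl} holds.

\begin{corollary}[Surfaces]\label{cor:surf}
An analytically integrable metric on a closed surface satisfies
\eqref{eq:weyl} for some $\varepsilon>0$ if and only if it has a geodesic
that is not closed.
\end{corollary}

The same torus families give a topological obstruction that depends on the
differentiable structure.

\begin{theorem}[Smooth rigidity]\label{thm:torus}
If $g$ is analytically integrable and $b_1(M)\geq n$, then $M$ is
diffeomorphic to $\T^n$. In particular, a manifold that is homeomorphic but
not diffeomorphic to $\T^n$ has no analytically integrable metric.
\end{theorem}

Such manifolds exist for $n\geq5$ \cite[\S15A]{Wall}. Taimanov \cite{Ta}
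proved that $b_1(M)\leq n$, and that in the case of equality $M$ has the
real cohomology ring of $\T^n$. Rudnev and Ten \cite{RT} identified $M$
with the torus under an additional generic condition.

Two questions are left open. Our exponent $\varepsilon$ depends on the
system and is not explicit. For $n\geq3$ we have not shown that
\eqref{eq:J} can fail only when all geodesics are closed.

\section{Proof strategy through the flat-torus model}\label{sec:outline}

\subsection{Why return times control the remainder}
The wave trace on a time interval $[-T,T]$ determines $\cN(\lambda)$ up to
an error of order $\lambda^{n-1}/T$. Orbits that do not return close to
their starting point contribute to this trace only at $t=0$. The remaining
orbits cost $\lambda^{n-1}$ times their measure. We therefore need $T$ to
be a small power of $\lambda$, and every loss to be polynomial in $T$.

\subsection{The flat two-torus}
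Take $M=\R^2/\Z^2$ and $F_2=p_1$. On the torus $p_1=b$, $p_2>0$, the flow
has frequency vector $\nu(b)=(b,\sqrt{1-b^2})$. A return within distance
$\delta$ at time $t$ means that $|t\nu(b)-k|<\delta$ for some $k\in\Z^2$.
The slope $\nu_1/\nu_2$ is then close to $k_1/k_2$. There are $O(T^2)$
relevant vectors $k$, and the slope has nonzero derivative. So the values
of $b$ that admit a return before time $T$ have measure at most $\delta$
times a power of $T$, once a small neighborhood of $b=\pm1$ is discarded.

\subsection{From the flat model to the general case}
In general the frequencies, and the derivative of their slope, may
degenerate at the singular fibers. We discard the points where one of
finitely many quantities is smaller than $\eta=1/T$ or larger than
$1/\eta$. Three facts are then needed.
\begin{enumerate}
\item The discarded set has measure at most a power of $\eta$. This is the
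sublevel estimate of Section~\ref{sec:tools}, and it is the main use of
analyticity.
\item On the remaining set the derivatives of the flow grow polynomially,
and a close return forces a resonance. Section~\ref{sec:rec} proves this
and bounds the measure of the resonances.
\item The microlocal argument involves only finitely many derivatives, so
its constants are polynomial in $1/\eta$. This is checked in
Section~\ref{sec:weyl}.
\end{enumerate}
Below, $C,c,N$ denote positive constants that may change from line to line.
They may depend on the system, on $t_0$ and on a number of derivatives, but
never on $\eta$, $t$, $\lambda$ or the point of $S$. The parameter $\eta$
is always small and positive.

\section{Real-analytic tools}\label{sec:tools}
``Subanalytic'' will mean globally subanalytic. A function is
\emph{constructible} if it is a polynomial, with subanalytic coefficients,
in the logarithms of finitely many positive subanalytic functions. We use
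the following standard facts.
\begin{enumerate}[label=(C\arabic*)]
\item Given finitely many subanalytic functions on an open subanalytic set,
one can partition that set, up to a null set, into finitely many connected
open subanalytic cells on which the functions are analytic. Their partial
derivatives are subanalytic there \cite{DM}.
\item In a family of sets defined by finitely many constructible equations
and inequalities, jointly in variables and parameters, the number of
connected components is uniformly bounded \cite[Theorem 3.3(ii)]{CJ};
this is the o-minimality theorem of \cite{DMM}.
\item The volume of the members of a bounded subanalytic family is a
constructible function of the parameter \cite{CLR}. A constructible
function of $\delta>0$ is, near $0$, a polynomial in $\log\delta$ whose
coefficients are convergent Puiseux series. If it tends to $0$ with
$\delta$, it is therefore $O(\delta^a)$ for some $a>0$.
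\end{enumerate}

\subsection{Torus families and their periods}
Write $f=(F_2,\dots,F_n)|_S$ and $X_i=X_{F_i}|_S$, so that $X_1=V$. These
fields commute and generate an action $\Phi_s$, $s\in\R^n$. They are
independent exactly off $\Crit f$, where they span $\ker df$. Let
$\Delta=f(\Crit f)$.

\begin{proposition}[{\cite[Proposition 4.1, Lemmas 4.4 and 4.5]{CJ}}]
\label{prop:fam}
There are finitely many open cells $B_\ell\subset\R^{n-1}\setminus\Delta$,
disjoint open invariant sets $U_\ell\subset S$, and subanalytic
homeomorphisms $\tau_\ell:B_\ell\times\T^n\to U_\ell$ with
$f(\tau_\ell(b,\cdot))=b$. The complement of $\bigcup U_\ell$ has dimension
at most $2n-2$. Each torus $\tau_\ell(b,\T^n)$ is an orbit of $\Phi$, with
stabilizer $P(b)\Z^n$. The $j$th column of $P(b)$ is the period of the
$j$th coordinate loop, and the entries of $P$ are constructible on
$B_\ell$.
\end{proposition}

The matrix $P$ is also analytic. Indeed, choose an analytic section
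$\varsigma$ of $f|_{U_\ell}$ near $b_0$. By the implicit function theorem,
each column of $P(b_0)$ extends to an analytic solution $s(b)$ of
$\Phi_s\varsigma(b)=\varsigma(b)$. The resulting loops vary continuously,
so $s(b)$ is the corresponding column of $P(b)$. Subdividing the cells by
(C1) and discarding a null set, we may assume that the first derivatives of
$P$ are constructible as well.

In the coordinates $(b,\theta)\mapsto\Phi_{P(b)\theta}\varsigma(b)$, with
$\theta\in\R^n/\Z^n$, we have
\begin{equation}\label{eq:angles}
 \varphi_t(b,\theta)=(b,\theta+t\nu(b)),\qquad \nu=P^{-1}e_1,\qquad
 \dd\mu=|\det P(b)|\dd b\dd\theta .
\end{equation}
The last formula holds because the flow times are conjugate to the $F_i$.

\subsection{A sublevel estimate}
\begin{lemma}\label{lem:sub}
Let $O\subset S$ be open, connected and subanalytic. Let $G$ be analytic
and constructible on $O$, and not identically zero. Then there is $a>0$
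such that, for $0<\delta<1$,
\[
 \mu\{|G|<\delta\}\leq C\delta^a,\qquad \mu\{|G|>1/\delta\}\leq C\delta^a .
\]
\end{lemma}
\begin{proof}
Using finitely many analytic charts, we may take $O$ to be a bounded open
set in Euclidean space, with Lebesgue measure. We may pass to the cells of
a partition as in (C1), since $G$ vanishes identically on none of them.

If $G$ is subanalytic and nonzero almost everywhere, the first estimate
follows from (C3). For general $G$, the inequality $|\log h|\leq h+1/h$
gives a subanalytic $H\geq\max(1,|G|)$. The first estimate for $1/H$
implies the second estimate for $G$.

For the first estimate write $G=\sum_\beta g_\beta L^\beta$, where
$L=(\log h_1,\dots,\log h_r)$. Let $D$ be the largest degree $|\beta|$ that
occurs, and $m$ the number of terms of degree $D$. We use induction on the
pair $(D,m)$, ordered lexicographically. The case $D=0$ has been treated.

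Pass to a cell on which all $g_\beta$ and $h_j$ are analytic. Choose a term
of degree $D$. If its coefficient $g_\beta$ vanishes identically, we delete
it. Otherwise we subdivide so that $g_\beta$ has no zeros, and put
$G'=G/g_\beta$. Since
\[
 \{|G|<\delta\}\subset\{|g_\beta|<\sqrt\delta\}\cup\{|G'|<\sqrt\delta\},
\]
it is enough to treat $G'$. There is nothing to prove if $G'$ is constant.
Otherwise some derivative $\partial_iG'$ is not identically zero. The
functions $\partial_i\log h_j$ are subanalytic, and the chosen term of $G'$
has coefficient $1$. Hence $\partial_iG'$ has degree at most $D$ and fewer
than $m$ terms of degree $D$. By induction the set
$\{|\partial_iG'|<\sqrt\delta\}$ has measure at most a power of $\delta$.

By (C2), the set $\{|G'|<\delta,\ |\partial_iG'|\geq\sqrt\delta\}$ meets
each line parallel to the $i$th axis in a bounded number of intervals. On
each of them $G'$ is monotone, so the interval has length at most
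$2\sqrt\delta$. By Fubini's theorem this set has measure $O(\sqrt\delta)$.
\end{proof}

\section{Proof of the non-recurrence theorem}\label{sec:rec}

\subsection{Estimates away from the singular fibers}
Consider the invariant sets
\[
 \Omega_\eta=\{z\in S:\dist(f(z),\Delta)\geq\eta\}.
\]
The function $\dist(f,\Delta)$ is subanalytic, and it is positive almost
everywhere by Proposition~\ref{prop:fam}. By (C3),
\begin{equation}\label{eq:omega}
 \mu(S\setminus\Omega_\eta)\leq C\eta^a
\end{equation}
for some $a>0$. Let $\Gamma$ be the Gram determinant of the $2n-1$ fields
$X_i,\nabla f_j$. It is analytic on $S$, and its zero set is $\Crit f$.
Points of $\Omega_\eta$ lie at distance at least $c\eta$ from $\Crit f$, so
\L ojasiewicz's inequality gives
\begin{equation}\label{eq:loj}
 \Gamma\geq c\eta^N\quad\text{on }\Omega_\eta .
\end{equation}

\begin{lemma}[Polynomial growth of derivatives]\label{lem:growth}
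For every $m$ there are $C,N$ with the following property. If
$u\in C^\infty(S)$ and $|t|\leq2/\eta$, then the derivatives of
$u\circ\varphi_t$ of order at most $m$ are bounded on $\Omega_\eta$ by
$C\eta^{-N}\|u\|_{C^m}$.
\end{lemma}
\begin{proof}
Off $\Crit f$, let $Y_1,\dots,Y_{n-1}$ be the combinations of the gradients
$\nabla f_j$ that satisfy $df(Y_j)=e_j$. Then $X_i,Y_j$ form a frame. The
components of this frame and of its dual are smooth functions on $S$
divided by powers of $\Gamma$. By \eqref{eq:loj}, each of their derivatives
is $O(\eta^{-N})$ on $\Omega_\eta$. So it suffices to estimate derivatives
taken along the frame.

We have $df([V,Y_j])=0$, hence $[V,Y_j]=\sum_ic_{ji}X_i$. The derivatives
of the $c_{ji}$ are again $O(\eta^{-N})$ on $\Omega_\eta$. Since
$\varphi_t$ preserves each $X_i$, integration of
$\frac d{dt}\varphi_t^*Y_j=\varphi_t^*[V,Y_j]$ gives
\begin{align*}
 X_i(u\circ\varphi_t)&=(X_iu)\circ\varphi_t,\\
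 Y_j(u\circ\varphi_t)&=(Y_ju)\circ\varphi_t
   -\sum_i\Bigl(\int_0^tc_{ji}\circ\varphi_s\dd s\Bigr)(X_iu)\circ\varphi_t .
\end{align*}
These identities hold for every smooth function $u$ on the regular set.
They express a derivative of order $m+1$ of $u\circ\varphi_t$ through
derivatives of order at most $m$ of the compositions of $X_iu$, $Y_ju$ and
$c_{ji}$ with the flow. As $\Omega_\eta$ is invariant, induction on $m$
completes the proof.
\end{proof}

\begin{lemma}[A close return is almost a period]\label{lem:return}
Let $z\in\Omega_\eta$, $f(z')=f(z)$ and $d(z,z')<\delta\leq c\eta^N$. Then
$z'=\Phi_sz$ for some $s\in\R^n$ with $|s|\leq C\eta^{-N}\delta$.
\end{lemma}
\begin{proof}
Put $e(y)=\exp_z\bigl(\sum_jy_j\nabla f_j(z)\bigr)$, using the exponential
map of $S$. The maps $(s,y)\mapsto\Phi_se(y)$ and $y\mapsto f(e(y))$ have
$C^2$ norms on the unit ball bounded independently of $z$. By
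\eqref{eq:loj}, their differentials at the origin have inverses of norm at
most $C\eta^{-N}$. The quantitative inverse function theorem, applied to
the first map, gives $z'=\Phi_se(y)$ with $|s|+|y|\leq C\eta^{-N}\delta$.
Then $f(e(y))=f(z)=f(e(0))$. The second map is injective on a ball of
radius $c\eta^N$, so $y=0$ if the exponent in the hypothesis is large
enough.
\end{proof}

\subsection{The direction of the frequency vector}
\begin{lemma}\label{lem:twist}
If the direction of $\nu$ is constant on an open set, then $\nu$ is
constant there. Condition \eqref{eq:J} holds if and only if $\nu$ is
nonconstant on every $B_\ell$.
\end{lemma}
\begin{proof}
In the coordinates \eqref{eq:angles}, $D\varphi_t$ fixes $\partial_\theta$
and sends $\partial_{b_m}$ to
$\partial_{b_m}+t\,\partial_m\nu\cdot\partial_\theta$. If
$\nu=\kappa(b)\nu_0$, the second term is $t(\partial_m\kappa/\kappa)V$. The
form $\alpha$ is invariant and bounded, and $\alpha(V)=1$. Therefore
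$\partial_m\kappa=0$.

Normal Jacobi fields are the projections of the vectors $D\varphi_t\xi$
with $\xi\in\ker\alpha$. By the Jacobi equation, a bounded Jacobi field has
bounded derivative. So all normal Jacobi fields on the torus over $b$ are
bounded exactly when $d\nu(b)=0$. Since $\nu$ is analytic on the connected
set $B_\ell$, the second assertion follows.
\end{proof}

\subsection{Sum over the resonances}
\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Put $\eta=1/T$. We may assume that $T$ is large. By \eqref{eq:omega} it is
enough to consider points of $\Omega_\eta\cap U_\ell$ for one index $\ell$.

\emph{Discard the degenerate tori.}
Let $\xi=\adj(P)e_1=(\det P)\nu$. Its direction is nonconstant by
Lemma~\ref{lem:twist}. Hence there are $i,j,m$ such that
\[
 W=\xi_i\,\partial_m\xi_j-\xi_j\,\partial_m\xi_i
\]
is not identically zero. Then $\xi_i$ is not identically zero either. All
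these functions are analytic and constructible. Set
\[
 B(\eta)=\{b\in B_\ell:\ \|P\|\leq\eta^{-1},\ |\det P|\geq\eta,\
 |\xi_i|\geq\eta,\ |W|\geq\eta\}.
\]
Apply Lemma~\ref{lem:sub} to the compositions of these functions with $f$.
It shows that the part of $U_\ell$ lying over $B_\ell\setminus B(\eta)$ has
measure at most a positive power of $\eta$, up to a constant. On $B(\eta)$
the slope $\sigma=\nu_j/\nu_i=\xi_j/\xi_i$ is defined, and
\begin{equation}\label{eq:bounds}
 \|P^{-1}\|+|\det P|\leq C\eta^{-N},\qquad |\nu_i|\geq c\eta^N,\qquad
 |\partial_m\sigma|=|W|/\xi_i^2\geq c\eta^N .
\end{equation}

\emph{A return gives a resonance.}
Let $z\in\Omega_\eta\cap U_\ell$ and $b=f(z)\in B(\eta)$. Suppose that
$d(\varphi_tz,z)<\delta$ with $t_0\leq|t|\leq1/\eta$, where $\delta$ is a
sufficiently high power of $\eta$. By Lemma~\ref{lem:return},
$te_1-s=P(b)k$ for some $k\in\Z^n$ and $|s|\leq C\eta^{-N}\delta$. Thus
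\[
 |t\nu(b)-k|\leq C\eta^{-N}\delta,\qquad |k|\leq C\eta^{-N}.
\]
Because $|t\nu_i|\geq ct_0\eta^N$, the integer $k_i$ is nonzero. It follows
that
\begin{equation}\label{eq:res}
 \Bigl|\sigma(b)-\frac{k_j}{k_i}\Bigr|
 =\frac{|\nu_j(k_i-t\nu_i)-\nu_i(k_j-t\nu_j)|}{|\nu_i|\,|k_i|}
 \leq C\eta^{-N}\delta .
\end{equation}

\emph{Measure the resonances.}
For real $v$ and $\delta'>0$, consider $\{b\in B(\eta):|\sigma-v|<\delta'\}$.
By (C2), this set meets every line parallel to the $m$th axis in a number
of intervals that is bounded independently of $v$, $\delta'$ and $\eta$. By
\eqref{eq:bounds}, each interval has length at most $C\eta^{-N}\delta'$.
Only $O(\eta^{-N})$ fractions occur in \eqref{eq:res}. The density of $\mu$
in \eqref{eq:angles} is also $O(\eta^{-N})$ over $B(\eta)$. So the
returning points over $B(\eta)$ have measure at most $C\eta^{-N}\delta$,
with $N$ independent of $\delta$. Now take $\delta=\eta^{N_0}$ with
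$N_0\geq N+1$ sufficiently large.
\end{proof}

\section{From non-recurrence to Weyl's law}\label{sec:weyl}
This section follows the scheme of \cite{DG,Vo1,Iv}. We give the details
because the cutoffs depend on $\eta$.

\subsection{Short-time asymptotics}
Let $\psi_j$ be an orthonormal basis with $Q\psi_j=\lambda_j\psi_j$. Fix
$t_0>0$ such that $2t_0$ is less than the injectivity radius. Fix an even
Schwartz function $\rho$ with $\hat\rho=1$ on $[-t_0,t_0]$ and
$\supp\hat\rho\subset(-2t_0,2t_0)$.

Using a finite atlas, fix linear maps $u\mapsto\Op_k(u)$ from $C^\infty(S)$
to classical pseudodifferential operators of order $k$. The principal
symbol of $\Op_k(u)$ is the extension of $u$ that is homogeneous of degree
$k$. Operator norms, and the remainders in the symbol calculus, are bounded
in terms of finitely many derivatives of the symbols.

We use three classical estimates for $\lambda\geq2$; see \cite{H68,DG} and
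\cite[\S29.1]{H4}:
\begin{gather}
 \cN(\lambda+1)-\cN(\lambda)=O(\lambda^{n-1}),\label{eq:unit}\\
 (\cN*\rho)(\lambda)=c_M\lambda^n+O(\lambda^{n-2}\log\lambda),
 \label{eq:smooth}\\
 \sum_jw(\lambda-\lambda_j)\langle\Op_0(u)\psi_j,\psi_j\rangle
 =\frac{\hat w(0)\lambda^{n-1}}{(2\pi)^n}\int_Su\dd\mu
   +O\bigl(\lambda^{n-2}\|u\|_{C^m}\bigr).\label{eq:local}
\end{gather}
In \eqref{eq:smooth} there is no term of order $\lambda^{n-1}$ because $Q$
has zero subprincipal symbol. In \eqref{eq:local}, $w$ is a fixed Schwartz
function with $\supp\hat w\subset[-t_0,t_0]$. The usual statement is for a
fixed $u$. The dependence on a single norm $\|u\|_{C^m}$ follows from the
Banach--Steinhaus theorem in the Fr\'echet space $C^\infty(S)$.

\subsection{The trace on non-returning cells}
By Theorem~\ref{thm:rec} and \eqref{eq:omega}, there is a set
$\mathcal G\subset\Omega_\eta$ with $\mu(S\setminus\mathcal G)\leq C\eta^a$
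and
\[
 d(\varphi_tz,z)\geq\eta^{N_0}\qquad
 (z\in\mathcal G,\ t_0\leq|t|\leq1/\eta).
\]
We may assume $a\leq1$. Put $r=\eta^{N_1}$. Choose $O(r^{1-2n})$ real
functions $\chi_\iota\in C^\infty(S)$ with $\sum\chi_\iota^2=1$, with
supports of diameter at most $r$, and with
$\|\chi_\iota\|_{C^m}=O(r^{-m})$ for each $m$. Call $\iota$ \emph{good} if
$\supp\chi_\iota$ meets $\mathcal G$, and \emph{bad} otherwise.

Lemma~\ref{lem:growth} gives $\|D\varphi_t\|\leq C\eta^{-N}$ on
$\Omega_{\eta/2}$. We can therefore fix $N_1$ so large that, for good
$\iota$,
\begin{equation}\label{eq:disjoint}
 \supp\chi_\iota\subset\Omega_{\eta/2},\qquad
 \varphi_t(\supp\chi_\iota)\cap\supp\chi_\iota=\emptyset
 \quad(t_0\leq|t|\leq1/\eta).
\end{equation}
Write $A_\iota=\Op_0(\chi_\iota)$.

\begin{lemma}\label{lem:trace}
For good $\iota$ and $t_0\leq|t|\leq1/\eta$, the operator
$A_\iota e^{-itQ}A_\iota^*$ has trace norm at most $C\eta^{-N}$.
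\end{lemma}
\begin{proof}
Let $K=n+1$. For $0\leq k\leq K$ the symbol calculus gives
\[
 i[Q,\Op_{-k}(u)]=\Op_{-k}(Vu)+\sum_{k<l\leq K}\Op_{-l}(D_{kl}u)+R_k(u).
\]
Here the $D_{kl}$ are differential operators on $S$, and
$\|R_k(u)\|_{L^2\to H^K}\leq C\|u\|_{C^m}$ for some $m$. Define
\[
 u_0(t)=\chi_\iota\circ\varphi_t,\qquad
 u_l(t)=\sum_{k<l}\int_0^t\bigl(D_{kl}u_k(s)\bigr)\circ\varphi_{t-s}\dd s
 \quad(1\leq l\leq K).
\]
Each $u_l(t)$ is supported in
$\varphi_{-t}(\supp\chi_\iota)\subset\Omega_{\eta/2}$. By
Lemma~\ref{lem:growth} and induction on $l$, any fixed $C^m$ norm of
$u_l(t)$ is $O(\eta^{-N})$ for $|t|\leq1/\eta$.

The operator $\tilde A(t)=\sum_l\Op_{-l}(u_l(t))$ satisfies
\[
 \tilde A(0)=A_\iota,\qquad
 \partial_t\tilde A-i[Q,\tilde A]=-\sum_kR_k(u_k(t)).
\]
The group $e^{itQ}$ is uniformly bounded on $H^K$, so Duhamel's formula
gives
\[
 \|e^{itQ}A_\iota e^{-itQ}-\tilde A(t)\|_{L^2\to H^K}\leq C\eta^{-N}.
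\]
For $|t|\geq t_0$, the supports of $u_l(t)$ and $\chi_\iota$ are disjoint
by \eqref{eq:disjoint}. Every term in the symbol expansion of
$\tilde A(t)A_\iota^*$ then vanishes, and so
$\|\tilde A(t)A_\iota^*\|_{L^2\to H^K}\leq C\eta^{-N}$. The same bound
follows for $e^{itQ}A_\iota e^{-itQ}A_\iota^*$. Finally, the inclusion
$H^{n+1}\to L^2$ is of trace class and $e^{itQ}$ is unitary.
\end{proof}

Introduce the nonnegative weights
\[
 x_j=\sum_{\iota\text{ bad}}\|A_\iota\psi_j\|^2,\qquad
 y_j=\sum_{\iota\text{ good}}\|A_\iota\psi_j\|^2,
\]
and put $u=\sum_{\iota\text{ bad}}\chi_\iota^2$. Then $0\leq u\leq1$ and
$u=0$ on $\mathcal G$. The operators
$A_\iota^*A_\iota-\Op_0(\chi_\iota^2)$ have order $-1$, and the sum of
their norms from $L^2$ to $H^1$ is $O(\eta^{-N})$. Hence
\begin{equation}\label{eq:weights}
 |x_j+y_j-1|+|x_j-\langle\Op_0(u)\psi_j,\psi_j\rangle|
 \leq C\eta^{-N}(1+\lambda_j)^{-1}.
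\end{equation}
Let $h$ be a Schwartz function with $\hat h$ supported in
$\{t_0\leq|t|\leq1/\eta\}$. The sum
$\sum_jh(\lambda-\lambda_j)\|A_\iota\psi_j\|^2$ is the trace of
\[
 A_\iota h(\lambda-Q)A_\iota^*
 =\frac1{2\pi}\int\hat h(t)e^{it\lambda}A_\iota e^{-itQ}A_\iota^*\dd t .
\]
Summing over the good indices and applying Lemma~\ref{lem:trace}, we obtain
\begin{equation}\label{eq:long}
 \Bigl|\sum_jh(\lambda-\lambda_j)y_j\Bigr|\leq C\eta^{-N}\|\hat h\|_{L^1}.
\end{equation}

\subsection{The Tauberian step}
\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $H$ be the indicator function of $[0,\infty)$ and put $D=H-H*\rho$. The
function $D$ is bounded and rapidly decreasing, and
\[
 \cN(\lambda)-(\cN*\rho)(\lambda)=\sum_jD(\lambda-\lambda_j).
\]
Choose a Schwartz function $w\geq|D|$ with
$\supp\hat w\subset[-t_0,t_0]$. For example, take $w_0\geq0$ with this
Fourier support and $w_0\geq1$ on $[-1,1]$, and set
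$w(s)=\sum_{k\in\Z}w_0(s-k)\sup_{[k-1,k+1]}|D|$.

Put $T=1/(2t_0\eta)$ and $h_T(s)=D(s)-D(Ts)=\int_s^{Ts}\rho$. By
\eqref{eq:weights} and \eqref{eq:unit}, the sum to be estimated equals
\[
 \sum_jD(\lambda-\lambda_j)x_j+\sum_jh_T(\lambda-\lambda_j)y_j
 +\sum_jD\bigl(T(\lambda-\lambda_j)\bigr)y_j+O(\eta^{-N}\lambda^{n-2}).
\]

\emph{The first sum.}
Bound $|D|$ by $w$, and use \eqref{eq:weights} and \eqref{eq:local}. Since
$\int u\dd\mu\leq C\eta^a$, this sum is
$O(\eta^a\lambda^{n-1}+\eta^{-N}\lambda^{n-2})$.

\emph{The second sum.}
We have $\hat h_T(t)=(\hat\rho(t/T)-\hat\rho(t))/(it)$. This function is
bounded and is supported in $\{t_0\leq|t|\leq1/\eta\}$. By \eqref{eq:long}
the sum is $O(\eta^{-N})$.

\emph{The third sum.}
Bound $|D(Ts)|$ by $w(Ts)$, and write $w(Ts)=T^{-1}k_T(s)+l_T(s)$, where
\[
 \hat k_T(t)=\hat w(t/T)\hat\rho(t),\qquad
 \hat l_T(t)=T^{-1}\hat w(t/T)\bigl(1-\hat\rho(t)\bigr).
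\]
By \eqref{eq:long}, the contribution of $l_T$ is $O(\eta^{-N})$. The
functions $k_T$ form a bounded set in Schwartz space. By \eqref{eq:unit}
and \eqref{eq:weights}, the contribution of $T^{-1}k_T$ is
$O(\eta\lambda^{n-1}+\eta^{-N}\lambda^{n-2})$.

Since $n\geq2$ and $a\leq1$, we have proved that
\[
 |\cN(\lambda)-(\cN*\rho)(\lambda)|
 \leq C\eta^a\lambda^{n-1}+C\eta^{-N}\lambda^{n-2}.
\]
Take $\eta=\lambda^{-1/(N+a)}$ and use \eqref{eq:smooth}. This gives
\eqref{eq:weyl} with $\varepsilon=a/(N+a)$.
\end{proof}

\section{A further consequence: surfaces}\label{sec:surf}
\begin{proof}[Proof of Corollary~\ref{cor:surf}]
If all geodesics are closed, the spectrum concentrates near an arithmetic
progression \cite[\S3]{DG}, and the remainder is not $o(\lambda)$. For the
converse, by Theorem~\ref{thm:weyl} it is enough to show that all geodesics
are closed when \eqref{eq:J} fails.

Here $f$ is a nonconstant analytic function on the three-manifold $S$, and
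$\Delta$ is finite. Call the components of $S\setminus f^{-1}(\Delta)$
\emph{families}. Each is the product of an interval and a torus, and $\nu$
is analytic on the interval. If \eqref{eq:J} fails, then $\nu$ is constant
on some family by Lemma~\ref{lem:twist}. If its direction is rational, some
$\varphi_t$ with $t>0$ is the identity on an open set, and hence on $S$.

Call a family \emph{rigid} if $\nu$ is constant on it with irrational
direction. Such a family contains no closed orbit. It remains to show that
rigid families do not exist. Suppose that they do, and let $K$ be the
closure of their union.

Call a point of $f^{-1}(c)$, $c\in\Delta$, \emph{ordinary} if near it
$f-c=\pm s^m$ for an analytic function $s$ with $ds\neq0$. On a disk
transverse to the flow, the non-ordinary points are isolated, because they
are singular points of a reduced analytic plane curve. They therefore form
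a finite union $Z$ of closed orbits.

\emph{Step 1: an orbit $\gamma\subset Z\cap K$ is isolated in its fiber.}
Suppose not. Let $\mathcal D$ be a small transverse disk centered at a point
of $\gamma$, and let $c=f(\gamma)$. The set $\{f=c\}$ cuts $\mathcal D$ into
finitely many sectors. A level of $f$ close to $c$ meets each sector in at
most one arc. Near its vertex each sector lies in one family, and for some
sector $\Xi$ that family is rigid. Choose an iterate $\Psi$ of the return
map that preserves the germ of $\Xi$.

For $z\in\Xi$ near the vertex, $z$ and $\Psi z$ lie on the same level arc.
Closing the orbit segment from $z$ to $\Psi z$ along that arc gives a loop
on a Liouville torus. Its class $k\in\Z^2$ is independent of $z$, by
continuity. On the torus consider the closed form
$\beta=\iota_V(d\theta_1\wedge d\theta_2)$. It vanishes along the flow and
is nonzero on transverse directions. Its integral along the arc from
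$\Psi z$ to $z$ is the constant $\det(\nu,k)$. This constant is nonzero,
since otherwise $\Psi z=z$ would give a closed orbit.

Choose $t_1>0$ smaller than every return time of $\mathcal D$. The flow box
of length $t_1$ over the whole level arc embeds in the torus, which has
area $1$ for $d\theta_1\wedge d\theta_2$. So the integral of $|\beta|$ over
the arc is at most $1/t_1$. On the other hand, if $z$ is close enough to
the vertex, then $z,\Psi z,\dots,\Psi^Lz$ all lie on the arc, with $L$ as
large as we like. This gives $L|\det(\nu,k)|\leq1/t_1$ for every $L$, a
contradiction.

A punctured neighborhood of such an orbit $\gamma$ is connected and lies in
one family, which must be rigid. Thus $\gamma$ is interior to $K$.

\emph{Step 2: ordinary points of $K$.}
Let $\Sigma$ be a component of $f^{-1}(c)\setminus Z$ that meets $K$. It is
a connected invariant surface, bordered on one side by a rigid family, so
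$\Sigma\subset K$. By Step~1 its closure misses $Z$, and it is compact.
After passing to a double cover of a neighborhood if necessary,
$s=\pm|f-c|^{1/m}$ is an analytic integral with $ds\neq0$ that vanishes on
$\Sigma$. By Liouville's theorem its levels are tori, with frequency vector
analytic in $s$. This vector is constant and irrational on one side of
$s=0$, hence for all small $s$. So $\Sigma$ is interior to $K$ and contains
no closed orbit.

It follows that $K$ is open and closed. Therefore $K=S$, and every closed
orbit lies in $Z$. But every closed Riemannian surface has infinitely many
closed geodesics. This is classical when the fundamental group is infinite,
and is the theorem of Bangert and Franks \cite{Ba,Fr} otherwise.
\end{proof}

\section{A further result: exotic tori}\label{sec:torus}
This section does not use \eqref{eq:J}. We refine Taimanov's covering
argument \cite{Ta} by recording the Maslov index together with the homology
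class. The last part of the proof is the Birkhoff-type argument of Bialy
and Polterovich \cite{BP}.

Off $\Crit f$, the fields $X_1,\dots,X_n$ span an invariant Lagrangian
subspace. Let $\sJ$ and $\sJ'$ be the matrices of their horizontal and
vertical components in an orthonormal basis. Along an orbit, the columns of
$\sJ$ are Jacobi fields with covariant derivatives $\sJ'$. The function
\[
 \Theta=\frac{\det(\sJ+i\sJ')^2}{|\det(\sJ+i\sJ')|^2}\in S^1
\]
is independent of the basis, continuous and subanalytic. For a path
$\gamma$, let $m(\gamma)$ be the total change of $\arg\Theta/2\pi$. For an
orbit segment $\gamma$, let $z(\gamma)$ be the number of points at which
$\sJ$ is singular, counted with multiplicity $\dim\ker\sJ$. Symplectic
Sturm theory \cite{Ar,Du} gives the following, with $C_n$ depending only
on $n$.
\begin{enumerate}[label=(S\arabic*)]
\item $z(\gamma)$ is finite and differs from $|m(\gamma)|$ by at most $C_n$.
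\item If no point of $\gamma$ is conjugate to its initial point, then
$z(\gamma)\leq C_n$.
\item If $\sJ$ is invertible at both ends, then $z(\gamma)$ is unchanged
by a small change of the initial covector.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $r=b_1(M)\geq n$. Integrating harmonic forms gives analytic maps
$\vartheta_1,\dots,\vartheta_r:M\to S^1$ that represent a basis of
$H^1(M;\Z)$. For a path $\gamma$ in $S$, let $v(\gamma)\in\R^r$ record the
total changes of $\arg(\vartheta_j\circ\pi)/2\pi$. On loops in the family
$U_\ell$, the functions $v$ and $m$ induce homomorphisms
$v_\ell:\Z^n\to\Z^r$ and $m_\ell:\Z^n\to\Z$.

\emph{Find a family with zero Maslov class.}
Any two points of a torus $\tau_\ell(b,\T^n)$ are joined by the image of a
straight segment in the coordinate cube $[0,1]^n$. These paths form a
subanalytic family. In a subanalytic family of continuous paths in $S^1$,
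the total change of argument is uniformly bounded \cite[Lemma 4.7]{CJ}.
Hence $v$ and $m$ are uniformly bounded on these connecting paths.

Given $h\in\Z^r\setminus\{0\}$, choose a based homotopy class with periods
$h$ and a shortest geodesic loop in that class. Remove a short final piece.
The remaining segment has no point conjugate to its initial point, and this
property survives a small perturbation. Since $\bigcup U_\ell$ is dense, we
obtain an orbit segment $\gamma$ in some $U_\ell$ with
$|v(\gamma)-h|\leq C$. By (S1) and (S2), $|m(\gamma)|\leq C$. Closing
$\gamma$ by a connecting path gives $k\in\Z^n$ with
\[
 |v_\ell(k)-h|\leq C,\qquad |m_\ell(k)|\leq C .
\]
Thus $\Z^r$ lies within bounded distance of the union of the finitely many
subspaces $v_\ell(\ker m_\ell)\otimes\R$. One of them must be $\R^r$. As
$r\geq n$, for this index we have $r=n$ and $m_\ell=0$, and $v_\ell$ is
injective. Fix a torus $L$ of this family.

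\emph{The torus $L$ covers $M$.}
Since $m_\ell=0$, the function $\Theta$ has a continuous argument on $L$,
which is bounded. By (S1), $z(\gamma)$ is bounded over all orbit segments
in $L$. Suppose that $\sJ$ is singular at some $p\in L$. Choose a short
orbit segment through $p$ at whose ends $\sJ$ is invertible. The flow on
$L$ is linear, so the orbit of $p$ returns arbitrarily close to $p$ at
arbitrarily large times. By (S3), every close return contributes to $z$,
which is a contradiction. So $\pi|_L$ is a local diffeomorphism, and hence
a covering.

\emph{The covering has one sheet.}
The map $\pi^*:H^1(M;\R)\to H^1(L;\R)$ is an isomorphism, because $r=n$ and
$v_\ell$ is injective. The torus $L$ is Lagrangian, so
$\alpha|_L=\pi^*\beta+du$ for a closed form $\beta$ on $M$ and a function
$u$ on $L$. In other words, each covector $p\in L$ equals $\beta$ plus the
differential of the local branch of $u$ determined by $p$.

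The set of pairs $(p,p')\in L\times L$ with $\pi p=\pi p'$ and $p\neq p'$
is a compact covering space of $M$. If it were nonempty, the function
$u(p)-u(p')$ would have a critical point on it. At that point the two
branches have the same differential, so $p=p'$, which is impossible.
Therefore $\pi:L\to M$ is a diffeomorphism.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ar} V.~I. Arnold, Sturm theorems and symplectic geometry,
\emph{Funct. Anal. Appl.} 19 (1985), 251--259.
\bibitem{Ba} V.~Bangert, On the existence of closed geodesics on
two-spheres, \emph{Internat. J. Math.} 4 (1993), 1--10.
\bibitem{Be} P.~B\'erard, On the wave equation on a compact Riemannian
manifold without conjugate points, \emph{Math. Z.} 155 (1977), 249--276.
\bibitem{BP} M.~Bialy and L.~Polterovich, Hamiltonian systems, Lagrangian
tori and Birkhoff's theorem, \emph{Math. Ann.} 292 (1992), 619--627.
\bibitem{BT} A.~V. Bolsinov and I.~A. Taimanov, Integrable geodesic flows on
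the suspensions of toric automorphisms, arXiv:math/9911193.
\bibitem{CG} Y.~Canzani and J.~Galkowski, Weyl remainders: an application of
geodesic beams, \emph{Invent. Math.} 232 (2023), 1195--1272.
\bibitem{CJ} X.~Chen and X.~Jiang, A proof of the analytic entropy
conjecture, arXiv:2610.14065.
\bibitem{CdV} Y.~Colin de Verdi\`ere, Spectre conjoint d'op\'erateurs
pseudo-diff\'erentiels qui commutent II, \emph{Math. Z.} 171 (1980), 51--73.
\bibitem{CLR} G.~Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du
volume des sous-analytiques, \emph{Illinois J. Math.} 44 (2000), 884--888.
\bibitem{DMM} L.~van den Dries, A.~Macintyre and D.~Marker, The elementary
theory of restricted analytic fields with exponentiation, \emph{Ann. of
Math.} 140 (1994), 183--205.
\bibitem{DM} L.~van den Dries and C.~Miller, Geometric categories and
o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.
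\bibitem{Du} J.~J. Duistermaat, On the Morse index in variational calculus,
\emph{Adv. Math.} 21 (1976), 173--195.
\bibitem{DG} J.~J. Duistermaat and V.~Guillemin, The spectrum of positive
elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29
(1975), 39--79.
\bibitem{Fr} J.~Franks, Geodesics on $S^2$ and periodic points of annulus
homeomorphisms, \emph{Invent. Math.} 108 (1992), 403--418.
\bibitem{H68} L.~H\"ormander, The spectral function of an elliptic operator,
\emph{Acta Math.} 121 (1968), 193--218.
\bibitem{H4} L.~H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators IV}, Springer, 1985.
\bibitem{IW} A.~Iosevich and E.~Wyman, Weyl law improvement for products of
spheres, \emph{Anal. Math.} 47 (2021), 593--612.
\bibitem{Iv} V.~Ivrii, \emph{Microlocal Analysis and Precise Spectral
Asymptotics}, Springer, 1998.
\bibitem{KMS} D.~V. Kosygin, A.~A. Minasov and Ya.~G. Sinai, Statistical
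properties of the spectra of Laplace--Beltrami operators on Liouville
surfaces, \emph{Russian Math. Surveys} 48:4 (1993), 1--142.
\bibitem{LLZ} F.~Liu, X.~Liu and X.~Zhang, Analytic Liouville integrable
geodesic flow has zero entropy, arXiv:2610.16640.
\bibitem{RT} M.~Rudnev and V.~Ten, Integrability versus topology of
configuration manifolds and domains of possible motions,
arXiv:math/0501413.
\bibitem{Ta} I.~A. Taimanov, Topological obstructions to integrability of
geodesic flows on non-simply-connected manifolds, \emph{Math. USSR Izv.} 30
(1988), 403--409.
\bibitem{Vo1} A.~V. Volovoy, Improved two-term asymptotics for the
eigenvalue distribution function of an elliptic operator on a compact
manifold, \emph{Comm. Partial Differential Equations} 15 (1990), 1509--1563.
\bibitem{Vo2} A.~V. Volovoy, Verification of the Hamilton flow conditions
associated with Weyl's conjecture, \emph{Ann. Global Anal. Geom.} 8 (1990),
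127--136.
\bibitem{Wall} C.~T.~C. Wall, \emph{Surgery on Compact Manifolds}, 2nd ed.,
Amer. Math. Soc., 1999.
\end{thebibliography}
\end{document}
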